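# The $t^{1/3}$ law and the scaling limit of spin transport in the integrable classical Heisenberg chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that equilibrium spin transport in the integrable isotropic classical Heisenberg chain is superdiffusive, with dynamical exponent $3/2$. At every positive temperature, including infinite temperature, the variance of the magnetization transfer is asymptotic to a positive constant times $t^{2/3}$. Under $1:2:3$ scaling the integrated spin field converges to a temperature-independent limit, which is a deterministic function of its Brownian initial condition. The proof applies Hoffmann's description of Bäcklund transformations of polygons to an infinite random polygon, and combines it with a maximum principle in the Bäcklund parameter.

## 1. Introduction

Let $(\gamma_n)_{n\in\mathbb Z}$ be a polygon in $\mathbb R^3$ with unit edges $S_n=\gamma_{n+1}-\gamma_n$. The discrete smoke ring flow is
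$$\dot\gamma_n=j_n:=\frac{2\,S_n\times S_{n-1}}{1+S_n\cdot S_{n-1}},\qquad \dot S_n=j_{n+1}-j_n. \tag{1}$$
The second equation is the integrable classical Heisenberg chain, also called the Ishimori or lattice Landau–Lifshitz chain [2]. The displacement $J_n(t)=\gamma_n(t)-\gamma_n(0)$ is, up to sign, the magnetization transferred across a bond. We normalize $\gamma_0(0)=0$.

For $\kappa\ge1$, the zero-field Gibbs measure $\mu_\kappa$ is the law of the stationary Markov chain on $\mathbb S^2$ with transition density
$$\kappa\Big(\frac{1+S\cdot S'}2\Big)^{\kappa-1}$$
with respect to the uniform probability measure. The inverse temperature is proportional to $\kappa-1$.

An *equilibrium solution* is a random, locally absolutely continuous solution of (1) such that $S(t)$ has law $\mu_\kappa$ for every $t\ge0$. For $\kappa>1$, Angelopoulos, Killip and Visan [3] constructed a global flow preserving $\mu_\kappa$.

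For $\kappa=1$, take a weak limit of periodic chains with independent uniform spins; this law is invariant by Liouville's theorem. The bound $\mathbb E|j_n|^{3/2}<\infty$ gives tightness. It also allows $j_n$ to be approximated in $L^1$ by bounded continuous functions, so the integrated equation passes to the limit.

### Earlier work

It is conjectured that $J_0(t)$ has size $t^{1/3}$ and that spin correlations spread over distances $t^{2/3}$. These are the Kardar–Parisi–Zhang (KPZ) exponents.

- Numerical evidence for this chain and its discrete-time version is due to Prosen and Žunkovič [4], Das, Kulkarni, Spohn and Dhar [5], Krajnik and Prosen [6], and Takeuchi et al. [7]. The review [8] also covers the quantum chain.
- For the quantum chain, a lower bound on the diffusion constant combined with Bethe ansatz calculations gives its divergence [9].
- The exponent was derived from a self-consistent kinetic argument by Gopalakrishnan and Vasseur [10]. The recent theory of Kethepalli, Urilyon and De Nardis [11] uses an effective soliton gas with a cutoff of order $t^{1/3}$. These arguments are not rigorous.
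- Aggarwal and Nicoletti [12] proved fluctuation and hydrodynamic theorems for the Toda lattice. They concern ballistic transport.

To my knowledge, neither the upper nor the lower bound of order $t^{1/3}$ had been proved for an isotropic integrable spin chain.

### Results

Let $B$ be a standard two-sided Brownian motion in $\mathbb R^3$, and put $\vartheta_xB=B(x+\cdot)-B(x)$.

**Theorem 1.** There are measurable maps $\mathcal J_s$, $s\ge0$, from paths to $\mathbb R^3$ with the following properties. Put
$$\Gamma(x,s)=B(x)+\mathcal J_s(\vartheta_xB).$$
For every $\kappa\ge1$ and every equilibrium solution:

**(a)** $\mathbb E|J_0(t)|^3\le C_\kappa t$ for $t\ge1$.

**(b)** As $\varepsilon\to0$,
$$\varepsilon\,\gamma_{\lfloor 3x/(\kappa\varepsilon^2)\rfloor}\Big(\frac{3s}{2(\kappa+1)\varepsilon^3}\Big)\longrightarrow\Gamma(x,s)$$
in finite-dimensional distributions, together with second moments.

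**(c)** The constant $\sigma^2=\mathbb E|\Gamma(0,1)|^2$ is finite and strictly positive. In particular,
$$\mathbb E|J_0(t)|^2\sim\sigma^2\Big(\frac{2(\kappa+1)}3\,t\Big)^{2/3}\qquad(t\to\infty).$$

By (b), the law of $\Gamma$ is rotation invariant, and $\Gamma(\lambda^2x,\lambda^3s)$ has the law of $\lambda\Gamma(x,s)$ for $\lambda>0$.

**Corollary 2.** (i) For $0<a<1$,
$$\frac{\mathbb E\,J_0(at)\cdot J_0(t)}{\mathbb E|J_0(t)|^2}\longrightarrow\frac{1+a^{2/3}-(1-a)^{2/3}}2 .$$

(ii) Suppose the law of the solution is translation invariant. Put $\ell_t=\frac3\kappa\big(\frac{2(\kappa+1)}3t\big)^{2/3}$ and $c(x)=\mathbb E\,\mathcal J_1(B)\cdot\mathcal J_1(\vartheta_xB)$. For even $f\in C_c^\infty(\mathbb R)$,
$$\sum_n \mathbb E[S_n(t)\cdot S_0(0)]\,f(n/\ell_t)\longrightarrow\kappa f(0)+\frac\kappa6\int cf''.$$
The limiting distribution is not supported at the origin.

Part (i) is the Ferrari–Spohn law observed numerically in [7]. We do not identify the limit in (ii) with the Prähofer–Spohn function, and we make no claim about the quantum chain.

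### Method

Hoffmann [1] constructs a Bäcklund transform of a polygon by carrying a segment of fixed length along it. Each edge acts on the direction of the segment by a Möbius map, which is the Lax matrix at a complex spectral parameter. For a periodic polygon, the two fixed points of the monodromy select two canonical transforms.

For a random polygon we replace these fixed points by the two Oseledets directions. The time evolution preserves them, and the mean rate at which it stretches them can be computed exactly. A maximum principle controls the fluctuations of this stretching. The Sym formula then converts this control into a bound on $J_0(t)$.

Several ingredients have precedents. Conservation laws built from Green's functions of Lax operators appear in [13]. Subharmonicity and two-block approximations of matrix products are used as in Goldstein and Schlag [14]. Equation (5) below is a differential form of the effective velocity equation of a soliton gas [15].

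**Notation.** We write $\|\cdot\|_p$ for the $L^p(\mathbb P)$ norm. The symbol $\mathcal O(Y)$ denotes a random variable with $\|\cdot\|_p\le C_pY$ for every finite $p$. For $M\in SL_2(\mathbb C)$, put $u(M)=\log\|M\|^2\ge0$. If $M$ depends holomorphically on a parameter, then $u(M)$ is continuous and subharmonic. We write $w=\xi+i\eta$ and $\Omega_r=\{|w|<r,\ \eta>0\}$.

## 2. The maximum principle

Let $\psi^\pm$ and $\psi'^\pm$ be two bases of unit vectors in $\mathbb C^2$. Suppose $M\in SL_2(\mathbb C)$ satisfies $M\psi^\pm\parallel\psi'^\pm$. Put
$$A=-\log|\det(\psi^-,\psi^+)|^2,\qquad A'=-\log|\det(\psi'^-,\psi'^+)|^2,\qquad H=\log|M\psi^-|^2.$$

**Lemma 3.** We have
$$\log|M\psi^+|^2=-H+A'-A,\qquad |H|\le u(M)\le|H|+A+A'+2. \tag{2}$$
The error $E=u(M)-H-A$ satisfies $E\ge-A$. For every $a\ge0$,
$$|E|\le4e^{-a}+4(a+2+A+A'-H)_+. \tag{3}$$

*Proof.* The identity in (2) follows from $\det M=1$. Since $\|M^{-1}\|=\|M\|$, we have $|H|\le u(M)$, and hence $E\ge-A$.

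The vectors of the basis dual to $\psi^\pm$ have norm $e^{A/2}$. Writing $M$ as a sum of two rank-one maps gives
$$\big|\,\|M\|-e^{(H+A)/2}\big|\le e^{(A'-H)/2}.$$
This proves (2). It also gives $|E|\le4e^{-a}$ when $H\ge a+1+A'$. Otherwise the bracket in (3) is at least $1+A$, and (3) follows from
$$-A\le E\le2\log2+2(A'/2-H)_+.\qquad\square$$

Fix $0<\rho\le1/4$ and real functions $L,v$. Assume that $L/\eta^2$ and $v$ are smooth on $\overline{\Omega_{4\rho}}$, and that
$$L/\eta^2>0,\qquad \eta^2\Delta L\ge1.9\,L, \tag{4}$$
$$v(0)=0,\qquad\Delta(vL)=v\,\Delta L. \tag{5}$$

A **medium** consists of the following data, jointly measurable in $w\in\Omega_{4\rho}$ and the randomness:

- matrices $T(y,x;w)\in SL_2(\mathbb C)$ for $x,y\in\mathbb Z$, holomorphic in $w$, with $T(z,y)T(y,x)=T(z,x)$;
- unit vectors $\psi_x^\pm(w)$ such that, for each $w$, almost surely $T(y,x)\psi_x^\pm\parallel\psi_y^\pm$.

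Put $A_x=-\log|\det(\psi_x^-,\psi_x^+)|^2$ and $Q(x,y)=\log|T(y,x)\psi_x^-|^2$. We require, uniformly in $x,y,w$:

- **(M1)** $A_x=\mathcal O(1)$, and $\mathbb EA_x$ does not depend on $x$.
- **(M2)** $Q(x,y)-(y-x)L$ has mean zero and is $\mathcal O(1+\eta|y-x|^{1/2})$.
- **(M3)** For intervals $I_1,I_2,\dots$ with disjoint interiors, the families $\{\|T(y,x;\cdot)\|:x,y\in I_k\}$ are independent.

By (2), reversing $x$ and exchanging $\psi^+$ with $\psi^-$ gives another medium, the *reflected* medium.

A **link** from a medium to a second, primed medium is a random holomorphic map $G:\Omega_{4\rho}\to SL_2(\mathbb C)$ such that, for each $w$, almost surely $G\psi_0^\pm\parallel\psi_0'^\pm$. Its **height** is $h=\log|G\psi_0^-|^2$. Nothing else is assumed about the joint law of the two media.

**Proposition 4.** Let $3/5\le\theta\le5/8$, $0<\theta_0<\theta$, $t\in\mathbb R$ and $\tau\ge\max(1,|t|)$. Let $h$ be the height of a link, and put $g=h-tvL$. If $\|g(w)\|_3\le C_0\tau^{\theta_0}$ on $\Omega_{4\rho}$, then
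$$\|g(w)\|_3\le C(1+\tau|w|^3)^\theta\quad\text{on }\Omega_{4\rho}.$$
The constant $C$ depends only on $C_0,\theta_0,\theta,\rho,L,v$ and the constants in (M1) and (M2).

We prove this in Section 4, after applying it to the chain.

## 3. The random Bäcklund transformation and the upper bound

### 3.1 The Lax pair

For $a\in\mathbb R^3$, let $\hat a=\sum_k a_k\sigma_k$, where the $\sigma_k$ are the Pauli matrices. Put
$$d_n=\frac{2(S_n+S_{n-1})}{1+S_n\cdot S_{n-1}},\qquad U_n=e^{-iw\hat S_n/2},\qquad V_n=-\frac i2\big(\sin w\;\hat j_n+(1-\cos w)\,\hat d_n\big).$$
Under $\mu_\kappa$ we have $|j_n|\le|d_n|\in L^q$ for every $q<2$.

Identify $a$ with the quaternion $-i\hat a$. Then
$$j_{n+1}S_n=2S_n-d_{n+1},\quad d_{n+1}S_n=j_{n+1}-2,\quad S_nj_n=2S_n-d_n,\quad S_nd_n=j_n-2.$$
These identities and (1) give $\dot U_n=V_{n+1}U_n-U_nV_n$.

Let $T_t(y,x)$ be the cocycle with $T_t(n+1,n)=U_n(t)$. Define $G_n(t,w)$ by $\dot G_n=V_nG_n$ and $G_n(0,w)=I$. It is entire in $w$, has determinant one, and is unitary for real $w$. In particular $\|G_n(t,\bar w)\|=\|G_n(t,w)\|$. Moreover,
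$$T_t(n,0)\,G_0=G_n\,T_0(n,0),\qquad G_n(t,w)=I-\tfrac{iw}2\hat J_n(t)+O(w^2). \tag{6}$$
The second relation is the Sym formula.

### 3.2 The stationary transform

Fix $w$ with $0<\eta\le1$. A unit vector $\psi\in\mathbb C^2$ determines the point $e=(\psi^*\sigma_k\psi)_k\in\mathbb S^2$. In this way $U_n$ acts by a Möbius map $e_n\mapsto e_{n+1}$. This is Hoffmann's recursion.

Put $a_n=S_n\cdot e_n$ and $b_n=S_n\cdot e_{n+1}$. Let $q_n=\log|U_n\psi_n|^2$, where the unit vector $\psi_n$ represents $e_n$. Diagonalizing $\hat S_n$ gives
$$e^{q_n}=\cosh\eta+a_n\sinh\eta,\qquad e^{-q_n}=\cosh\eta-b_n\sinh\eta. \tag{7}$$

We use the identity
$$\int_{\mathbb S^2}\frac{(1+S\cdot S')^{\kappa-1}}{(\cosh\eta-\sinh\eta\;S\cdot e)^{\kappa+1}}\,dS=C_\kappa(\cosh\eta+\sinh\eta\;S'\cdot e)^{\kappa-1}. \tag{8}$$
To prove it, view the integrand as a function of the null vector $(1,S)$ in Minkowski space. It is homogeneous of degree $-2$, so its integral is Lorentz invariant. A boost taking $(\cosh\eta,\sinh\eta\,e)$ to $(1,0)$ gives (8).

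Give $(S_{n-1},e_n)$ the rotation invariant law in which $b_{n-1}$ has density proportional to $(\cosh\eta-b\sinh\eta)^{-\kappa-1}$. By (8), $a_n$ has density proportional to $(\cosh\eta+a\sinh\eta)^{\kappa-1}$. By (7), $b_n$ then has the law of $b_{n-1}$.

We obtain a two-sided stationary chain whose spin marginal is $\mu_\kappa$. The variable $q_n$ has density proportional to $e^{\kappa q}$ on $[-\eta,\eta]$. Hence
$$L:=\mathbb Eq_n=\eta\coth\kappa\eta-\frac1\kappa=\frac\kappa3\eta^2+O(\eta^4). \tag{9}$$

The sequence $(b_n)$ is itself a Markov chain. Any two rows of the spin kernel are at total variation distance at most some $\delta_\kappa<1$. The same therefore holds for $(b_n)$, uniformly in $w$. Solving the Poisson equation and applying Azuma's inequality gives, for bounded $F$,
$$\sum_{k=1}^n\big(F(b_k)-\mathbb EF(b_k)\big)=\mathcal O(\sqrt n\,\sup|F|). \tag{10}$$

Thus the Lyapunov exponents of $T$ are $\pm L/2$. By Oseledets' theorem there are unique lines $\mathbb C\psi_x^-$ and $\mathbb C\psi_x^+$ whose images under $T(y,x)$ decay exponentially as $y\to-\infty$ and $y\to+\infty$, respectively. They are limits of singular directions, and so are jointly measurable.

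The first line depends only on $(S_n)_{n<x}$, and the second only on $(S_n)_{n\ge x}$. The stationary direction $e_x$ decays backwards, so it is the direction of $\psi_x^-$.

These data form a medium:

- The joint law of the two half-chains has density at most $\kappa$ with respect to the product of their laws. Under that product, the two directions are independent and uniform. Hence $\mathbb P(A_x>y)\le\kappa e^{-y}$, which with stationarity gives (M1).
- (M2) follows from (10) and $|q_n|\le\eta$.
- A rotation invariant function of $(S_n)_{n\ge x}$ is independent of $(S_n)_{n\le x}$. This gives (M3).

### 3.3 The height of the time evolution

Fix $t\ge1$. The variables $u(G_n(t,w))$ are bounded in $L^{3/2}$ uniformly in $n$, so they are almost surely $o(|n|)$. By (6), $G_0$ preserves exponential decay at either end of the chain. It is therefore a link from the medium of $S(0)$ to that of $S(t)$. The same holds at every site.

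Let $h_n=\log|G_n\psi_n^-|^2$. Then (6) and the equation for $G_n$ give
$$h_n-h_0=Q_t(0,n)-Q_0(0,n),\qquad h_n=\int_0^t\sinh\eta\,(\cos\xi\;j_n+\sin\xi\;d_n)\cdot e_n\,dt'. \tag{11}$$
Here $e_n$ is the direction of $\psi_n^-$ at time $t'$.

Given $(S_k)_{k<n}$, the conditional means of $j_n$ and $d_n$ are $0$ and $2S_{n-1}$. The integrand in (11) is therefore
$$2\sin\xi\,\sinh\eta\;b_{n-1}+D_n, \tag{12}$$
where $(D_n)$ is a martingale difference sequence in $n$, bounded in $L^q$ for each $q<2$.

By (7), $\sinh\eta\;\mathbb Eb_n=\cosh\eta-\mathbb Ee^{-q_n}$. Thus $\mathbb Eh_n=t\Lambda$, where
$$\Lambda=2\sin\xi\;\frac{\kappa\coth(\kappa\eta)\sinh\eta-\cosh\eta}{\kappa-1}=\frac{2(\kappa+1)}3\,\xi\eta^2\big(1+O(|w|^2)\big). \tag{13}$$
For $\kappa=1$, the fraction is its limit $\cosh\eta-\eta/\sinh\eta$.

Put $P=2\kappa^2/\sinh^2\kappa\eta$. If $y''=\lambda y$, then $F=\kappa\coth(\kappa\eta)\,y-y'$ satisfies $F''=(P+\lambda)F$. Taking $y=\eta$ and $y=\sinh\eta$ yields
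$$\Delta L=PL,\qquad\Delta\Lambda=P\Lambda.$$
Since $\eta^2P\to2$ as $\eta\to0$, conditions (4) and (5) hold with $v=\Lambda/L$ and sufficiently small $\rho$.

Next we bound $g=h_0-t\Lambda$ by averaging over $n$ sites:
$$g=\frac1n\sum_{k=1}^n(h_k-t\Lambda)-\frac1n\sum_{k=1}^n(h_k-h_0).$$
The second average is $\mathcal O(\sqrt n)$ by (11) and (M2). The first has $L^q$ norm at most $Ctn^{1/q-1}$ for $1<q<2$. This follows from (10), (12) and the martingale inequality $\mathbb E|\sum D_k|^q\le C\sum\mathbb E|D_k|^q$.

For $y\ge1$, take $q=1.9$ and $n=\lceil y^{1.8}\rceil$. Markov's inequality gives
$$\mathbb P(|g|>y)\le Ct^{1.9}y^{-3.52}.$$
Hence $\|g\|_3\le Ct^{0.54}$. Proposition 4, with $\tau=t$ and $\theta=3/5$, now gives
$$\|h_0(w)-t\Lambda(w)\|_3\le C(1+t|w|^3)^{3/5},\qquad w\in\Omega_{4\rho}. \tag{14}$$

### 3.4 Proof of Theorem 1(a)

By (2), (13), (14) and symmetry under conjugation,
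$$\|u(G_0(t,w))\|_3\le C(1+t|w|^3),\qquad|w|<4\rho. \tag{15}$$
Let $r=\rho t^{-1/3}$, and let $Y$ be the supremum of $u(G_0)$ on $|w|\le r$. By subharmonicity, $Y$ is at most a constant times the average of $u(G_0)$ over $|w|\le2r$. So $\|Y\|_3\le C$.

The function $u(G_0)$ vanishes on the real axis. Comparison with harmonic measure in $\Omega_r$ gives $u(G_0(t,i\eta))\le CY\eta/r$. By (6), $u(G_0(t,i\eta))=\eta|J_0(t)|+O(\eta^2)$. Therefore $|J_0(t)|\le CY/r$. $\square$

## 4. Proof of Proposition 4

Put $N(w)=1+\tau|w|^3$. Call a family of random variables indexed by $K\ge1$ *negligible* if it is $\mathcal O(K^{-a})$ for every $a$. We repeatedly use the following consequence of Markov's inequality: if $Y=\mathcal O(K^\alpha)$, $\alpha'>\alpha$ and $c>0$, then $(Y-cK^{\alpha'})_+$ is negligible. Uniform moment bounds pass to integrals in $w$ by Minkowski's inequality.

Below, $s$ is a small radius. The constants in $\mathcal O$ and $C_s$ may depend on $s$; constants written $C$ do not.

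### 4.1 An approximate mean value inequality

Fix $w_0=\xi_0+i\eta_0\in\Omega_{2\rho}$ and a number $K\ge N(w_0)^{3/5}$. Use the coordinate $\zeta=(w-w_0)/\eta_0$ on $|\zeta|\le1/4$, and put
$$\ell=L/\eta_0^2,\qquad X=t\eta_0^2v.$$
The function $\ell$ is bounded above and below by positive constants, and has bounded derivatives. Also
$$h=g+X\ell,\qquad\|X\|_{C^2}\le CK^{5/3},\qquad\Delta(X\ell)=X\Delta\ell. \tag{16}$$

**Lemma 5.** Let $D\subset\{|\zeta|\le1/4\}$ be a disc with centre $\zeta_0$ and radius $s$. Let $y$ be deterministic with $|y|\le CK$, and let $F=\pm(g+y\ell)$. Then
$$F(\zeta_0)\le\frac1{|D|}\int_DF+\mathcal O(K^{11/12})+C_sK^5\|F_-\|_{L^3(D)}.$$

*Proof.* First take the plus sign. We follow $G$ by a spatial transfer matrix, chosen locally in $\zeta$ to cancel the large term $X\ell$ in $h$.

**Setup.** Put
$$x_k=k\lceil K^{1/6}\eta_0^{-2}\rceil,\qquad b=x_1\eta_0^2\in[K^{1/6},2K^{1/6}],\qquad Z_k=Q'(0,x_k)-kb\ell.$$
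Apply Lemma 3 to $M_k=T'(x_k,0)G$. It gives
$$u(M_k)=H_k+A_0+E_k,\qquad H_k=F+(X+kb-y)\ell+Z_k.$$

Choose a smooth $\chi\ge0$, supported in $[-1,1]$, with $\sum_k\chi(\cdot-k)=1$. Set
$$\chi_k=\chi\Big(\frac{y+b+K^{11/12}-X}b-k\Big).$$
Only indices $|k|<k_0$ occur, for some $k_0\le CK^{3/2}$. We have $\|\chi_k\|_{C^2}\le CK^3$, and $Z_k=\mathcal O(K^{5/6})$ for $|k|\le k_0$. On the support of $\chi_k$,
$$K^{11/12}\le X+kb-y\le CK^{11/12}. \tag{17}$$

Let $\varphi\ge0$ be the radial function supported in $D$ with $\Delta\varphi=|D|^{-1}1_D-\delta_{\zeta_0}$. It has a logarithmic singularity, and $\nabla\varphi\in L^{3/2}$. Hence
$$\Delta(\varphi\chi_k)=-\chi_k(\zeta_0)\delta_{\zeta_0}+f_k,\qquad\|f_k\|_{L^{3/2}}\le C_sK^3.$$

Subharmonicity gives $\sum_k\langle u(M_k),\Delta(\varphi\chi_k)\rangle\ge0$. Expanding this and using (16), we get
$$\begin{aligned}0\le{}&\langle F+A_0,\Delta\varphi\rangle+\sum_k\int\varphi\chi_k\,(X+kb-y)\,\Delta\ell\\&+\sum_k\langle E_k,\Delta(\varphi\chi_k)\rangle+\sum_k\langle Z_k,\Delta(\varphi\chi_k)\rangle.\end{aligned} \tag{18}$$
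The $A_0$ term is $\mathcal O(1)$. The first sum is $O(K^{11/12})$ by (17).

**The terms $E_k$.** Since $E_k\ge-A_0$, the atoms contribute at most $A_0(\zeta_0)$.

For the remaining part, use (3) with $a=cK^{11/12}$, where $2c\le\inf\ell$. By (17), on the support of $\chi_k$,
$$|E_k|\le4F_-+4e^{-a}+4(2+A_0+A'_{x_k}+|Z_k|-a)_+.$$
The last two terms are negligible. By Hölder's inequality, the second sum in (18) is at most $\mathcal O(1)+C_sK^{9/2}\|F_-\|_{L^3(D)}$.

**The terms $Z_k$.** Put $\Phi_k=\varphi\sum_{l>k}\chi_l$, so that $0\le\Phi_k\le\varphi$. Summation by parts turns the last sum in (18) into
$$\langle Z_{-k_0},\Delta\varphi\rangle+\sum_{k=-k_0}^{k_0-1}\langle Z_{k+1}-Z_k,\Delta\Phi_k\rangle. \tag{19}$$
The first term is $\mathcal O(K^{5/6})$. The increment $Z_{k+1}-Z_k$ is $Q'(x_k,x_{k+1})$ minus its mean.

Define
$$Y_k=u\big(T'(x_{k+1},x_{k-1})\big)-u\big(T'(x_k,x_{k-1})\big).$$
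For these two matrices, the quantity $H$ of Lemma 3 is $2b\ell+\mathcal O(\sqrt b)$ and $b\ell+\mathcal O(\sqrt b)$. The quantity $A$ is the same for both. By (3) with $a=cb$, the difference $Q'(x_k,x_{k+1})-Y_k$ is negligible. The measure $\Delta\Phi_k$ has total variation polynomial in $K$. We may therefore replace $Z_{k+1}-Z_k$ by $Y_k-\mathbb EY_k$ in (19), with negligible error.

Let $u$ be either of the two subharmonic functions defining $Y_k$. By (2), it is $\mathcal O(b)$ at each point. Since $0\le\Phi_k\le\varphi$,
$$0\le\langle u,\Delta\Phi_k\rangle\le\langle u,\Delta\varphi\rangle=\mathcal O(b).$$
Thus $\langle Y_k,\Delta\Phi_k\rangle=\mathcal O(b)$. By (M3), these variables are independent for even $k$, and also for odd $k$. The Marcinkiewicz–Zygmund inequality bounds their centred sum by $\mathcal O(b\sqrt{k_0})=\mathcal O(K^{11/12})$. Inserting these bounds in (18) proves the plus case.

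**The minus sign.** Use the reflected media, and replace $t$ by $-t$. By (2), $g$ becomes $-g+A_0'-A_0$. Apply the plus case with $K^{11/12}-y$ in place of $y$, that is, to the function
$$F+K^{11/12}\ell+A_0'-A_0.$$
This differs from $F$ by $\mathcal O(K^{11/12})$. Its negative part is at most $F_-$ plus a negligible term. $\square$

### 4.2 Linearization

Let $\operatorname{Av}_sf(w)$ be the average of $f$ over the disc with centre $w$ and radius $s\eta$. Define the excess of $g$ over the level $K$ by
$$\mathcal E_K(w)=\Big(\operatorname{Av}_{1/4}\big[(|g|-K)_+^3\big](w)\Big)^{1/3}.$$

**Lemma 6.** Let $s\le1/512$, $w\in\Omega_{2\rho}$ and $K\ge N(w)^{3/5}$. Then, at $w$,
$$\Big|\frac{\operatorname{Av}_sL}L\,g-\operatorname{Av}_sg\Big|\le Cs^{8/3}K+C_sK^{10}\mathcal E_K+\nu_K, \tag{20}$$
where $\nu_K\ge0$ is negligible, uniformly in $w$.

*Proof.* Use the coordinate $\zeta$ centred at $w$, and write $\mathcal E=\mathcal E_K(w)$.

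Let $y$ and $a\ge0$ be deterministic and of size at most $CK$. Apply Lemma 5 to $a\ell\pm(g-y\ell)$ on a disc $D$ with centre $\zeta_0$ and radius $r$. This gives
$$\begin{aligned}\Big|(g-y\ell)(\zeta_0)-\frac1{|D|}\int_D(g-y\ell)\Big|\le{}&Cr^2a+\mathcal O(K^{11/12})\\&+C_rK^5\big\|(|g-y\ell|-a\ell)_+\big\|_{L^3(D)}.\end{aligned} \tag{21}$$

First take $y=0$, $a=K/\inf\ell$, $r=s^{1/3}$ and $|\zeta_0|\le s$. Let $g^K$ be $g$ truncated at $\pm K$. The average of $g$ over $D$ differs from that of $g^K$ by at most $C_s\mathcal E$. Moving the centre of $D$ to $0$ changes the average of $g^K$ by at most $CKs/r$.

Since $r^2=s/r=s^{2/3}$, there is a random number $y$ with $|y|\le CK$ such that, for $|\zeta|\le s$,
$$|g(\zeta)-y\ell(\zeta)|\le Cs^{2/3}K+\mathcal O(K^{11/12})+C_sK^5\mathcal E. \tag{22}$$
We may round $y$ to a multiple of $sK$. It then takes at most $C/s$ values, so (21) applies to it.

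Now use (21) on the disc $|\zeta|\le s$, with this $y$ and with $a=C's^{2/3}K$ for a large constant $C'$. By (22), the $L^3$ norm in (21) is at most $C_sK^5\mathcal E$ plus a negligible term. Therefore, at the centre,
$$\big|g-\operatorname{Av}_sg+y(\operatorname{Av}_s\ell-\ell)\big|\le Cs^{8/3}K+\mathcal O(K^{11/12})+C_sK^{10}\mathcal E.$$
Since $\operatorname{Av}_s\ell-\ell=O(s^2)$, (22) allows us to replace $y$ by $g/\ell$ here. Finally, $\mathcal O(K^{11/12})$ is at most $s^{8/3}K$ plus a negligible term. $\square$

### 4.3 Deterministic inequalities

Let $\mathcal K(w)$ be the least $K\in\{1,2,4,\dots\}$ such that $\mathcal E_{K'}(w)\le K'^{-10}$ for all dyadic $K'\ge K$. Put
$$m_1(w)=\|g(w)\|_3,\qquad m_2(w)=\|\mathcal K(w)\|_3.$$
Write $f^*(w)$ for the supremum of $f$ on the disc of radius $3\eta/4$ about $w$.

**Lemma 7.** For every $\delta>0$ and $s\le1/512$,
$$m_2\le C(m_1^*+N)\quad\text{on }\Omega_{2\rho}, \tag{23}$$
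$$m_2\le\delta m_2^*+C_\delta(m_1^*+N^{3/5})\quad\text{on }\Omega_\rho, \tag{24}$$
$$\frac{\operatorname{Av}_sL}L\,m_1\le\operatorname{Av}_sm_1+Cs^{8/3}(m_2+N^{3/5})+C_s\quad\text{on }\Omega_\rho. \tag{25}$$

*Proof.* Let $D(w)$ be the disc of radius $\eta/4$ about $w$, and put $I=\operatorname{Av}_{3/4}|g|(w)$. Then $\|I\|_3\le m_1^*(w)$.

Almost everywhere on $D(w)$ we have $|g|\le u(G)+CN(w)$. Subharmonicity and (2) give
$$\sup_{D(w)}u(G)\le C(I+N(w))+\mathcal O(1).$$
This proves (23).

For (24), cover $\bigcup_{w'\in D(w)}D(w')$ by a bounded number of discs $D(w_l)$ with $|w_l-w|\le9\eta/16$. Fix a small dyadic number $\epsilon$, and choose $s$ so that $Cs^{8/3}\le\epsilon/2$ in (20).

Let $K$ be dyadic, with $K\ge\max_l\mathcal K(w_l)$ and $K\ge CN(w)^{3/5}$. Then $\mathcal E_K\le CK^{-10}$ on $D(w)$. Since $\operatorname{Av}_sL\ge L$, (20) gives
$$|g|\le C_\epsilon(I+1)+\epsilon K/2+\nu_K\quad\text{a.e. on }D(w).$$
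If also $\epsilon K/2\ge C_\epsilon(I+1)$, then $\mathcal E_{\epsilon K}(w)\le(\operatorname{Av}_{1/4}\nu_K^3)^{1/3}(w)$.

The right side is negligible. By a union bound, it is at most $K^{-10}$ for all dyadic $K$ beyond a random threshold of size $\mathcal O(1)$. Hence
$$\mathcal K(w)\le2\epsilon\sum_l\mathcal K(w_l)+C_\epsilon\big(I+N(w)^{3/5}\big)+\mathcal O(1).$$
Taking norms, with $\epsilon$ small enough, proves (24).

For (25), use (20) with the least dyadic $K\ge\max(\mathcal K(w),N(w)^{3/5})$. Then $K^{10}\mathcal E_K\le1$. Bound $\nu_K$ by its sum over all admissible dyadic values, which is $\mathcal O(1)$, and take norms. $\square$

### 4.4 The barrier

Put
$$W=1+\tau^\theta\big(\eta^{3\theta}+\tfrac1{25}|w|^{3\theta}\big).$$
This function is comparable to $N^\theta$. Since $3\theta\le15/8$,
$$\eta^2\Delta W\le\Big(3\theta(3\theta-1)+\frac{9\theta^2}{25}\Big)\tau^\theta\eta^{3\theta}\le1.8\,W.$$
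Taylor's formula and (4) give
$$\frac{\operatorname{Av}_sW}W\le1+\frac{1.8}8s^2+Cs^3,\qquad\frac{\operatorname{Av}_sL}L\ge1+\frac{1.9}8s^2-Cs^3. \tag{26}$$
Let $\mathfrak m=\sup_{\Omega_{4\rho}}m_1/W$. It is finite by hypothesis, and we must bound it uniformly.

Put $c=(\theta-\theta_0)/(3\theta)$ and $\widetilde W=(1+\mathfrak m)W+\tau|w|^{1/c}$. Then $\widetilde W^*\le C\widetilde W$.

By (23), the ratio $m_2/\widetilde W$ has a finite supremum on $\Omega_{2\rho}$, and is at most $C$ on $\Omega_{2\rho}\setminus\Omega_\rho$. By (24) with small $\delta$, its value on $\Omega_\rho$ is at most half that supremum plus $C$. Thus $m_2\le C\widetilde W$ on $\Omega_{2\rho}$. In particular,
$$m_2\le C(1+\mathfrak m)W\quad\text{for }|w|<\min(\rho,\tau^{-c}).$$

In this region, (25) and (26) give
$$\Big(1+\frac{1.9}8s^2-Cs^3\Big)\frac{m_1}W\le\Big(1+\frac{1.8}8s^2+Cs^{8/3}\Big)\mathfrak m+C_s.$$
In the rest of $\Omega_{4\rho}$ we have $W\ge\tau^{\theta_0}/C$, so $m_1/W\le C$ by hypothesis.

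Fix $s$ sufficiently small. We obtain $\mathfrak m\le(1-s^2/100)\,\mathfrak m+C_s$, which proves Proposition 4. $\square$

## 5. The scaling limit

### 5.1 The Brownian medium

For a Brownian motion $B$ and $z\in\mathbb C$, define $T_B(y,x;z)$ for $y\ge x$ by the Itô equation
$$dT=-\frac{iz}2\,d\hat B(y)\,T-\frac{3z^2}8\,T\,dy,\qquad T(x,x)=I.$$
For $y<x$, take inverses. The solution has determinant one. It is entire in $z$, because its Picard series converges locally uniformly.

Write $z=\xi+i\eta$ with $\eta>0$. For a unit vector $\psi$ independent of the increments after $x$, Itô's formula gives
$$d\log|T\psi|^2=\eta\,e\cdot dB+\eta^2dy,\qquad |e|=1.$$
So the Oseledets directions $\psi_x^\pm$ exist. They depend on the increments on opposite sides of $x$, and hence are independent and uniform.

Thus $T_B$ defines a medium with $L=\eta^2$, with uniform constants on the whole upper half-plane. The rescaled cocycle $T_B(R^{-2}y,R^{-2}x;Rz)$ has the same law for every $R>0$.

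Put $n_\varepsilon(x)=\lfloor3x/(\kappa\varepsilon^2)\rfloor$. For a polygon with edge law $\mu_\kappa$, let $B^\varepsilon(x)=\varepsilon(\gamma_{n_\varepsilon(x)}-\gamma_0)$.

**Lemma 8.** For fixed $x,y,z$ with $\operatorname{Im}z>0$, the path $B^\varepsilon$, the matrix $T(n_\varepsilon(y),n_\varepsilon(x);\varepsilon z)$ and the lines $\mathbb C\psi_0^\pm(\varepsilon z)$ converge jointly in law to their Brownian counterparts.

*Proof.* Put $\alpha=(\kappa-1)/2$. Since $\mathbb E[S_n\mid S_{n-1}]=\frac\alpha{1+\alpha}S_{n-1}$, the vectors
$$D_n=(1+\alpha)S_n-\alpha S_{n-1}$$
are bounded, stationary, ergodic martingale differences. Their covariance is $(\kappa/3)I$. Their partial sums differ from those of $S_n$ by a bounded amount. The martingale invariance principle gives $B^\varepsilon\Rightarrow B$.

Let $C_n=e^{-i\varepsilon z\alpha\hat S_{n-1}/2}=I+O(\varepsilon)$. Then
$$C_{n+1}U_nC_n^{-1}=I-\frac{i\varepsilon z}2\hat D_n-\frac{\varepsilon^2z^2}8\Big[(1+\alpha)^2+\alpha^2-2\alpha(1+\alpha)\hat S_n\hat S_{n-1}\Big]+O(\varepsilon^3).$$
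The bracket has mean $\kappa I$. By the ergodic theorem, the partial sums of these matrices minus $I$ converge to $-\frac{iz}2\hat B(y)-\frac{3z^2}8yI$.

On bounded intervals, the martingale parts of these sums have uniformly bounded quadratic variation, and the remaining parts have uniformly bounded variation. Under these conditions, solutions of a linear stochastic equation converge jointly with their driving processes (Kurtz–Protter [16]). This proves convergence of the matrices.

Finally, the sine of the angle between $\psi_0^-$ and the top left singular vector of $T(0,-n)$ is at most $e^{-Q(-n,0)}$. Take $n=n_\varepsilon(x)$. By (M2) and (9), this bound tends to zero in probability as $x\to\infty$, uniformly for small $\varepsilon$. The same bound holds for $T_B$. This proves convergence of $\mathbb C\psi_0^-$, and reflection treats $\mathbb C\psi_0^+$. $\square$

### 5.2 Uniqueness

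For $s>0$, an **$s$-evolution** is a random triple $(B,B',G)$ with these properties:

- Each of $B$ and $B'$ is a standard two-sided Brownian motion.
- $G:\mathbb C\to SL_2(\mathbb C)$ is entire and unitary on $\mathbb R$, with $G(0)=I$.
- $G$ is a link from $T_B$ to $T_{B'}$ on the upper half-plane. For some finite $C$, its height satisfies
$$\|h(z)-s\xi\eta^2\|_3\le C(1+|z|)^{9/5}. \tag{27}$$

**Lemma 9.** If $(B,B',G)$ and $(B,B'',\widetilde G)$ are $s$-evolutions with the same $B$, then $G=\widetilde G$ almost surely.

*Proof.* The matrix $F=\widetilde GG^{-1}$ is a link from $T_{B'}$ to $T_{B''}$. Its height is $h_F=\tilde h-h$, so $\|h_F(z)\|_3\le C(1+|z|)^{9/5}$.

Rescale by $z=Rw$ with $R\ge1$. Apply Proposition 4 with
$$L=\eta^2,\quad v=0,\quad t=0,\quad\rho=\tfrac14,\quad\theta_0=0.61,\quad\theta=\tfrac58,\quad\tau=R^{180/61}.$$
The hypothesis holds because $\tau^{\theta_0}=R^{9/5}$. For $z\in\Omega_R$ we get
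$$\|h_F(z)\|_3\le C\big(1+R^{-3/61}|z|^3\big)^{5/8},$$
with $C$ independent of $R$.

Let $R\to\infty$. By (2) and symmetry under conjugation, $\mathbb E\,u(F(z))$ is bounded on $\mathbb C$. The circular means of $u(F)$ increase with the radius, so by monotone convergence they are almost surely bounded.

A nonnegative subharmonic function on $\mathbb C$ with bounded circular means is bounded. Liouville's theorem gives $F\equiv F(0)=I$. $\square$

Apply Lemma 9 to two copies of an $s$-evolution that are conditionally independent given $B$. It shows that $G=\mathcal G_s(B)$ for a measurable map $\mathcal G_s$. The same coupling of two different $s$-evolutions shows that $\mathcal G_s$ is the same for all of them.

### 5.3 Proof of Theorem 1(b)

Fix $s>0$, and put
$$t=\frac{3s}{2(\kappa+1)\varepsilon^3},\qquad G^\varepsilon(z)=G_0(t,\varepsilon z).$$
Let $B^\varepsilon$ and $B'^\varepsilon$ be the rescaled polygons at times $0$ and $t$, each translated to pass through the origin at $x=0$.

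By (15), subharmonicity and Montel's theorem, the $G^\varepsilon$ are tight as entire functions. Let $(B,B',G)$ be a subsequential limit in law of $(B^\varepsilon,B'^\varepsilon,G^\varepsilon)$.

Fix $z$ in the upper half-plane. The limits in Lemma 8 are measurable functions of the limiting path. Hence the Oseledets lines of both media converge jointly with the triple. It follows that $G$ is a link, and that the heights converge in law.

By (13), $t\Lambda(\varepsilon z)\to s\xi\eta^2$. Then (14) and Fatou's lemma give (27). So $(B,B',G)$ is an $s$-evolution. In particular, $s$-evolutions exist, and
$$(B^\varepsilon,G^\varepsilon)\Rightarrow(B,\mathcal G_s(B))$$
without passing to a subsequence.

The same argument at the site $n_\varepsilon(x)$ gives the limit $\mathcal G_s(\vartheta_xB)$. All these limits are functions of $B$, so the convergence holds jointly for finitely many pairs $(x,s)$.

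Define $\mathcal J_0=0$, and define $\mathcal J_s$ for $s>0$ by
$$\partial_z\mathcal G_s\big|_{z=0}=-\tfrac i2\hat{\mathcal J}_s.$$
The definition of an $s$-evolution does not involve $\kappa$, so neither does $\mathcal J_s$. By (6), $\varepsilon J_{n_\varepsilon(x)}(t)$ converges to $\mathcal J_s(\vartheta_xB)$ jointly with $B^\varepsilon$. This is the asserted convergence.

Third moments are bounded, by part (a) and the martingale decomposition in Lemma 8. Hence second moments converge. $\square$

## 6. The lower bound and the corollary

**Proof of Theorem 1(c).** Part (a) shows that $\sigma$ is finite. Suppose that $\sigma=0$. Then $\mathcal J_1(\vartheta_xB)=0$ almost surely for each $x$.

In the $1$-evolution constructed above, $B'(x)=\Gamma(x,1)-\Gamma(0,1)$. Hence $B'=B$. Passing to the limit in (6) gives
$$\mathcal G_1(\vartheta_1B)=T_B(1,0)\,\mathcal G_1(B)\,T_B(1,0)^{-1}.$$
The trace of $G=\mathcal G_1(B)$ is thus invariant under the ergodic shift $\vartheta_1$. So it is a deterministic entire function.

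Let $p(z)$ be twice the logarithm of the spectral radius of $G(z)$. Since $\det G=1$, the function $p$ is deterministic. It is harmonic wherever it is positive, because the larger eigenvalue is locally holomorphic there.

Since $B'=B$, the vector $\psi_0^-$ is an eigenvector of $G$. Therefore $|h|=p$, and (27) gives
$$\big|p(z)-|\xi|\eta^2\big|\le C(1+|z|)^{9/5}.$$

For large $R$, the function $p$ is then positive, and hence harmonic, on the disc with centre $R(1+i)$ and radius $R/2$. But the average of $\xi\eta^2$ over this disc exceeds its value at the centre by $R^3/16$. The mean value property would give $R^3/16\le CR^{9/5}$ for all large $R$, which is false.

Thus $\sigma>0$. The variance asymptotics follow from (b) with $(x,s)=(0,1)$. $\square$

**Proof of Corollary 2.** (i) A time shift of an equilibrium solution is again an equilibrium solution. The proof of Theorem 1 uses only estimates uniform over equilibrium solutions, so the solution may be allowed to depend on $\varepsilon$. Hence the variance asymptotics apply to $J_0(t)-J_0(at)$, with $(1-a)t$ in place of $t$. Polarization gives the claim.

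(ii) Put $C(n,t)=\mathbb E\,S_n(t)\cdot S_0(0)$ and $c_t(n)=\mathbb E\,J_n(t)\cdot J_0(t)$. The identity $S_n(t)-S_n(0)=J_{n+1}(t)-J_n(t)$ gives
$$C(n,t)+C(-n,t)-2C(n,0)=c_t(n+1)-2c_t(n)+c_t(n-1).$$
Also $C(n,0)=\big(\frac{\kappa-1}{\kappa+1}\big)^{|n|}$, which sums to $\kappa$.

Take $\varepsilon^{-3}=2(\kappa+1)t/3$. By Theorem 1, $\varepsilon^2c_t(n_\varepsilon(x))\to c(x)$ boundedly. Multiplying the identity by $f(n/\ell_t)$ and summing by parts gives the stated limit.

The function $c$ is even and continuous, and $c(0)=\sigma^2>0$. It tends to zero at infinity, because $\mathbb E\mathcal J_1=0$ and the Brownian shift is mixing. So $c$ cannot be affine on $(0,\infty)$, and $c''$ is not supported at the origin. $\square$
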